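\documentclass[12pt,centertags,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ddc}{dd^c}
\newcommand{\dc}{d^c}
\newcommand{\C}{\mathbb{C}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\title[Optimal modulus of continuity of Monge-Amp\`ere potentials]{The complex Sobolev space and the optimal modulus of continuity of Monge-Amp\`ere potentials}
\author{Claude}
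\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a compact K\"ahler manifold $(X,\omega)$ of dimension $n\geq2$, Dinh, Ko\l odziej and Nguyen proved that the equation $(\ddc u+\omega)^n=\mu$ has a H\"older continuous solution exactly when $\mu$ is a H\"older continuous functional on the complex Sobolev space $W^*(X)$. We find the sharp form of both implications. If $\mu$ has exponent $\alpha$, then $u$ has the modulus of continuity $r^{2\alpha/n}|\log r|^{(1-\alpha)/(2n)}$ (in the sense of Zygmund when $n=2$ and $\alpha=1$). This is optimal on every projective manifold, logarithm included. If $u$ has exponent $\gamma$, then $\mu$ has the optimal exponent $\gamma/(\gamma+2n(2-\gamma))$. For densities in $L^p$, $1<p<\infty$, we show that $u$ is H\"older continuous with the endpoint exponent $2(p-1)/(np)$.
\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

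Throughout, $(X,\omega)$ is a connected compact K\"ahler manifold of dimension $n\geq2$ with $\int_X\omega^n=1$, and $\ddc=\frac i\pi\partial\bar\partial$. Given a probability measure $\mu$ on $X$, we study the equation
$$(\ddc u+\omega)^n=\mu$$
in the sense of Bedford and Taylor \cite{BT}. A continuous $\omega$-plurisubharmonic ($\omega$-psh) solution $u$ is unique up to an additive constant. We call it the {\it potential} of $\mu$. Our purpose is to determine how the regularity of $u$ and that of $\mu$ control each other.

When $\mu$ has a density in $L^p$ with $p>1$, Ko\l odziej proved that the potential exists and is H\"older continuous \cite{Ko98,Ko08}. Write $p^*=p/(p-1)$. All exponents below $2/(np^*+1)$ were obtained in \cite{DDGKPZ}. Recently, Hu and Zhou \cite{HZ} reached all exponents below $2/(np^*)$; they report that McCleerey has announced the same estimate. Larger exponents are excluded by examples going back to Pli\'s \cite{Pl,GKZ,DDGKPZ}, and the endpoint $2/(np^*)$ is left open in \cite{HZ}.

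Many measures with H\"older continuous potentials are singular. The whole class was characterized by Dinh and Nguy\^en using super-potentials \cite{DN}, and by Dinh, Ko\l odziej and Nguyen \cite{DKN} using the {\it complex Sobolev space} $W^*(X)$ of \cite{DS,Vig}. A real function $f\in W^{1,2}(X)$ belongs to this space if some closed positive $(1,1)$-current $T$ satisfies $df\wedge\dc f\leq T$. Its norm is
$$\|f\|_*:=\|f\|_{L^1}+\min_T\|T\|^{1/2},\qquad\text{where }\ \|T\|:=\int_XT\wedge\omega^{n-1}.$$

\begin{definition}\rm
For $0<\alpha\leq1$, let $[\mu]_\alpha\in[0,\infty]$ be the smallest constant such that
$$|\mu(f)|\leq[\mu]_\alpha\|f\|_{L^1}^\alpha\qquad\text{for all smooth $f$ with }\|f\|_*\leq1.$$
If it is finite, $\mu$ is called {\it $W^*(X)$-H\"older continuous with exponent $\alpha$}.
\end{definition}

The case $\alpha=1$ is that of bounded densities. The main theorem of \cite{DKN} says that $\mu$ has a H\"older continuous potential if and only if $[\mu]_\alpha<\infty$ for some $\alpha$. The exponent given there for the potential is $2\alpha/(n+1)$, and the authors expect that it can be improved \cite[Remark 4.3]{DKN}. Put
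$$m_\alpha(r):=r^{\frac{2\alpha}n}\,\big(1+|\log r|\big)^{\frac{1-\alpha}{2n}}.$$
The following is the main result of this paper.

\begin{theorem}\label{t:main}
Let $0<\alpha\leq1$.
\begin{itemize}
\item[(a)] Let $\mu$ be a probability measure with $[\mu]_\alpha\leq A$ and let $u$ be its potential. If $(n,\alpha)\neq(2,1)$, then
$$|u(x)-u(x')|\leq C\,m_\alpha(\dist(x,x'))\qquad\text{for all }x\neq x'\text{ in }X.$$
If $(n,\alpha)=(2,1)$, then $|u(z+\xi)+u(z-\xi)-2u(z)|\leq C|\xi|$ in the charts of a fixed finite atlas. The constant $C$ depends only on $X,\omega,\alpha$ and $A$.
\item[(b)] If $X$ is projective, there are a probability measure $\mu$ with $[\mu]_\alpha<\infty$, a constant $c>0$ and, in some chart, points $x_k\to0$ and non-zero vectors $\xi_k\to0$ such that the potential $u$ of $\mu$ satisfies
$$u(x_k+\xi_k)+u(x_k-\xi_k)-2u(x_k)\geq c\,m_\alpha(|\xi_k|).$$
\end{itemize}
\end{theorem}

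So $m_\alpha$ cannot be replaced by any function which is $o(m_\alpha)$ at $0$. In particular, for $\alpha<1$ the potential has every H\"older exponent below $2\alpha/n$ but need not have the exponent $2\alpha/n$. The logarithm disappears for measures dominated by a power of the volume. This settles the endpoint question above.

\begin{theorem}\label{t:Lp}
Let $0<\alpha\leq1$ with $(n,\alpha)\neq(2,1)$. Let $\mu$ be a probability measure such that $\mu(E)\leq A(\int_E\omega^n)^\alpha$ for all Borel sets $E$. Then its potential is H\"older continuous with exponent $2\alpha/n$ and with a constant depending only on $X,\omega,\alpha,A$. In particular, if $\mu$ has a density in $L^p$ with $1<p<\infty$, its potential is of class $C^{2/(np^*)}$.
\end{theorem}

The opposite implication also has a sharp form.

\begin{theorem}\label{t:converse}
Let $0<\gamma\leq1$ and $\alpha(\gamma):=\gamma/(\gamma+2n(2-\gamma))$. If $u$ is $\omega$-psh and H\"older continuous with exponent $\gamma$, then $\mu=(\ddc u+\omega)^n$ satisfies $[\mu]_{\alpha(\gamma)}<\infty$. On every $(X,\omega)$ there is such a function $u$ with $[\mu]_\alpha=\infty$ for all $\alpha>\alpha(\gamma)$.
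\end{theorem}

We finally sharpen the local theorem of \cite{DKN}. On a bounded domain $\Omega\subset\C^n$, the norm of $W^*(\Omega)$ and the $W^*(\Omega)$-H\"older continuity are defined as above, using the standard K\"ahler form and currents of finite mass on $\Omega$.

\begin{theorem}\label{t:local}
Let $\Omega\subset\C^n$ be a smooth bounded strictly pseudoconvex domain. Let $\mu$ be a finite positive measure with compact support in $\Omega$ which is $W^*(\Omega)$-H\"older continuous with exponent $\alpha$, where $(n,\alpha)\neq(2,1)$. Then the continuous psh solution of $(\ddc u)^n=\mu$, $u|_{b\Omega}=0$, has the modulus of continuity $Cm_\alpha$ on $\overline\Omega$ for some $C>0$.
\end{theorem}

Two points are not decided here. We do not know whether the Zygmund bound for bounded densities on surfaces can be replaced by a Lipschitz bound. On non-projective manifolds, we prove the optimality of the power $2\alpha/n$ (Remark \ref{r:general}) but not that of the logarithmic factor.

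Let us describe the method. The proofs in \cite{DDGKPZ,DN,DKN} apply a stability estimate to the difference between $u$ and a regularization of $u$. We also regularize, but only at a scale $\delta$ where the desired estimate is nearly at its worst. At that scale, the regularization has a large Laplacian wherever it is far from $u$. As a result, the Monge-Amp\`ere mass of a superlevel set of the difference controls the volume of the next superlevel set. After a truncation, it also controls the $W^*$-norm of a cut-off function of that set. The hypothesis on $\mu$ then closes an iteration of De Giorgi type. The truncation is obtained from an envelope, and it produces the logarithm.

Section \ref{s:known} collects the tools and states the local proposition on which the upper bounds rest. This proposition is proved in Section \ref{s:key}. In Section \ref{s:proof} we deduce Theorems \ref{t:main}(a), \ref{t:Lp} and \ref{t:local}. Section \ref{s:converse} contains the proof of Theorem \ref{t:converse}, and Section \ref{s:example} that of Theorem \ref{t:main}(b).

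\section{Some known results and the plan of the proof}\label{s:known}

We write $B_R$ for the ball $\{|z|<R\}$ in $\C^n$, $\beta:=\ddc|z|^2$, and $|E|$ for the Lebesgue measure of $E$. The trace of $\theta=\frac i\pi\sum\theta_{j\bar k}dz_j\wedge d\bar z_k$ is $\tr\theta:=\sum\theta_{j\bar j}$. We denote by $\chi_r$ a standard radial mollifier supported in $B_r$. The image of a chart of $X$ is always assumed to contain $\overline B_4$. The signs $\lesssim$ and $\simeq$ hide positive multiplicative constants.

Besides the convergence theorems and the comparison principle of \cite{BT}, we use the following facts.

\begin{itemize}
\item[(F1)] Under the hypotheses of Theorem \ref{t:main}(a), \ref{t:Lp} or \ref{t:local}, the solution $u$ exists and is H\"older continuous with some exponent; see \cite[Theorems 1.2 and 1.4]{DKN} and \cite{Ko08}. In the first two cases, its oscillation is bounded in terms of $X,\omega,\alpha,A$. This is Ko\l odziej's uniform estimate \cite{Ko98,EGZ}. For Theorem \ref{t:main}(a), the required domination of $\mu$ by the square of the capacity is given by \cite[Proposition 4.1]{DKN} and its proof. For Theorem \ref{t:Lp}, the density is bounded in some $L^p$ with $p>1$.
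\item[(F2)] Let $F>0$ be smooth on a fixed closed ball of $\C^k$. There is a smooth psh function $\phi$, vanishing on the boundary, with $\det(\phi_{j\bar l})=F$ \cite{CKNS}. It satisfies $\|\phi\|_\infty^k\leq C_p\|F\|_{L^p}$ for every $p>1$ \cite{Ko98}.
\item[(F3)] If $h\in W^{1,2}(\C)$ is continuous with compact support, then
$$|\{h\geq1\}|\leq|\{h>0\}|\exp\big(-4\pi/\|\nabla h\|_{L^2}^2\big).$$
This is Carleman's inequality for planar condensers, see \cite{PS}.
\end{itemize}

The next lemma is a variant of inequalities of B\l ocki \cite{Bl} and Xing \cite{Xi}.

\begin{lemma}\label{l:BX}
Let $\varphi,\psi$ be continuous psh functions on an open set $G\subset\C^n$. Put $w:=\psi-\varphi$ and assume that $U:=\{w>0\}\Subset G$. Then, for every smooth psh function $\phi:G\to[-1,0]$,
$$\int_U\big(w^{n-1}\ddc\psi+(n-1)w^{n-2}dw\wedge\dc w\big)\wedge(\ddc\phi)^{n-1}\leq(n-1)!\int_U(\ddc\varphi)^n.$$
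\end{lemma}

\proof
Suppose first that $\varphi,\psi$ are smooth. By Stokes' theorem, the left side equals $\int w_+^{n-1}\ddc\varphi\wedge(\ddc\phi)^{n-1}$. For $k\geq1$ we have $\ddc(w_+^k)\geq-k\1_Uw^{k-1}\ddc\varphi$. So, for a smooth closed positive $(n-1,n-1)$-form $S$,
$$\int w_+^k\,\ddc\phi\wedge S=\int\phi\,\ddc(w_+^k)\wedge S\leq k\int_Uw^{k-1}\ddc\varphi\wedge S.$$
It suffices to use this for $k=n-1,\ldots,1$.

In general, apply the smooth case to $\varphi*\chi_r$ and $\psi*\chi_r-\eta$ near $\overline U$, with $\eta>0$. The convolutions converge locally uniformly and in $W^{1,2}_{\rm loc}$. For small $r$, the domain of integration lies in the compact set $\{w\geq\eta/2\}\subset U$. We conclude by letting $r\to0$ and then $\eta\to0$.
\endproof

\begin{lemma}\label{l:ext}
Fix a chart of $X$. If $\Phi:B_3\to[0,\Lambda]$ is continuous and psh, there is a continuous $C\Lambda\omega$-psh function on $X$ equal to $\Phi$ on $B_1$, with $C$ independent of $\Phi$ and $\Lambda$. It is $\gamma$-H\"older continuous if $\Phi$ is. In particular, a smooth function $F$ supported in $B_1$ with $dF\wedge\dc F\leq\ddc\Phi$ satisfies $\|F\|_*\lesssim\|F\|_{L^1}+\Lambda^{1/2}$.
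\end{lemma}

\proof
The psh function $\max\{\Phi,\Lambda(|z|^2-2)\}$ equals $\Phi$ on $B_1$ and $\Lambda(|z|^2-2)$ outside $B_2$. Multiply it by a fixed cut-off function supported in $B_3$ and equal to $1$ near $\overline B_2$.
\endproof

We now localize our hypotheses. For a finite positive measure $\mu$ on $B_1$, consider the following two conditions.
\begin{itemize}
\item[(W)] We have $|\mu(F)|\leq A\|F\|_{L^1}^\alpha\Lambda^{(1-\alpha)/2}$ whenever $\Lambda\geq1$, $F$ is Lipschitz with compact support in $B_1$, $|F|\leq1$, and $dF\wedge\dc F\leq\ddc\Phi$ for some continuous psh function $\Phi:B_4\to[0,\Lambda]$.
\item[(V)] We have $\mu(E)\leq A|E|^\alpha$ for all Borel sets $E\subset B_1$.
\end{itemize}
The Cauchy-Schwarz inequality gives
\begin{equation}\label{e:jensen}
d(F*\chi_r)\wedge\dc(F*\chi_r)\leq(dF\wedge\dc F)*\chi_r.
\end{equation}
So Lemma \ref{l:ext} applies to $F*\chi_r$ and $\Phi*\chi_r$. Since $|\mu(f)|\leq[\mu]_\alpha\|f\|_{L^1}^\alpha\|f\|_*^{1-\alpha}$ for smooth $f$, a measure on $X$ satisfies (W) in any chart with $A=C[\mu]_\alpha$.

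\begin{proposition}\label{p:key}
Let $0<\alpha\leq1$ and let $\mu$ satisfy {\rm(W)} or {\rm(V)}. Put $m:=m_\alpha$ in the first case and $m(r):=r^{2\alpha/n}$ in the second. Let $0<\delta\leq1$, let $\varphi,\psi$ be continuous psh functions on an open set $G\subset B_1$, and put $w:=\psi-\varphi$. Assume that
\begin{itemize}
\item[(i)] $\{w>0\}\Subset G$ and $\sup w>1$;
\item[(ii)] $(\ddc\varphi)^n\leq\mu$ on $G$;
\item[(iii)] $\ddc\psi\geq\theta$ for a semi-positive $(1,1)$-form $\theta$ with $L^1_{\rm loc}$ coefficients such that $\tr\theta\geq\delta^{-2}$ a.e.\ on $\{w>0\}$.
\end{itemize}
Then $A\,m(\delta)^n\geq c$ for a constant $c>0$ depending only on $n$ and $\alpha$.
\end{proposition}

In the application, $\varphi$ and $\psi$ are essentially $u/t$ and a regularization of $u/t$ at scale $\delta$, where $t$ is the error of the regularization. The conclusion then reads $t\lesssim m(\delta)$.

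\section{Narrow sets and truncation in the complex Sobolev space}\label{s:key}

In this section, constants depend only on $n$, $\alpha$ and the exponent $N$ when it occurs, unless we say otherwise. For a semi-positive $(1,1)$-form $\theta$ with $L^1$ coefficients and compact support in $B_3$, define
$$\cN(\theta):=\sup\Big\{\int\theta\wedge(\ddc\phi)^{n-1}:\ \phi:B_3\to[-1,0]\text{ smooth and psh}\Big\}.$$
For a continuous function $h\in W^{1,2}$ with compact support in $B_3$, put $\cE(h):=\cN(dh\wedge\dc h)$. Let $\pi_j:\C^n\to\C^{n-1}$ be the projection which forgets $z_j$.

\begin{lemma}\label{l:slice}
Let $g_j$ be the function on $\C^{n-1}$ obtained by integrating $\theta_{j\bar j}$ along the fibres of $\pi_j$. Then $\|g_j\|_{L^N}\lesssim\cN(\theta)$ for each $1\leq N<\infty$.
\end{lemma}

\proof
We can assume $N>1$. Let $F>0$ be smooth on the closed ball of radius $3$ in $\C^{n-1}$ and let $\phi$ be given by (F2). Then
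$$\int g_jF\simeq\int\theta\wedge\big(\ddc(\phi\circ\pi_j)\big)^{n-1}\leq\|\phi\|_\infty^{n-1}\cN(\theta)\lesssim\|F\|_{L^{N/(N-1)}}\,\cN(\theta).$$
The lemma follows by duality.
\endproof

\begin{definition}\rm
A Borel set $E\Subset B_1$ is {\it $(\delta,M)$-narrow} if there is a form $\theta$ as above with $\cN(\theta)\leq M$ and $\tr\theta\geq\delta^{-2}$ a.e.\ on $E$.
\end{definition}

The model is the $\delta$-neighbourhood of a piece of complex hypersurface.

\begin{lemma}\label{l:narrow}
If $E$ is $(\delta,M)$-narrow, then $|E|\lesssim\delta^2M$. Moreover, for $h$ as above, $\lambda>0$ and $N\geq1$,
$$|E\cap\{h\geq1\}|\lesssim e^{-\pi/\lambda}|\{h>0\}|+\delta^2M\big(\cE(h)/\lambda\big)^N.$$
\end{lemma}

\proof
Let $\theta$ be as in the definition and $g_j$ as in Lemma \ref{l:slice}. Then $|E|\leq\delta^2\sum\|g_j\|_{L^1}\lesssim\delta^2M$.

Let $S_j\subset\C^{n-1}$ be the set over which the fibre integral of $|\partial h/\partial z_j|^2$ exceeds $\lambda$. Lemma \ref{l:slice} for $dh\wedge\dc h$ gives $|S_j|\lesssim(\cE(h)/\lambda)^{2N}$. Applying (F3) on almost every fibre over the complement of $S_j$, we get
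$$|\{h\geq1\}\setminus\pi_j^{-1}(S_j)|\leq e^{-\pi/\lambda}|\{h>0\}|.$$
The remaining part of $E\cap\{h\geq1\}$ lies in $E':=E\cap\bigcap_j\pi_j^{-1}(S_j)$, and
$$|E'|\leq\delta^2\int_{E'}\tr\theta\leq\delta^2\sum_j\int_{S_j}g_j\leq\delta^2\sum_j\|g_j\|_{L^2}|S_j|^{1/2}.$$
One more use of Lemma \ref{l:slice} ends the proof.
\endproof

To use (W), we have to dominate $df\wedge\dc f$ by a closed positive current. The next lemma does this outside an exceptional set, whose size is controlled by $\cE(f)$.

\begin{lemma}\label{l:env}
Let $f$ be smooth with compact support in $B_1$ and let $\Lambda\geq1$. There is a $C^{1,1}$ function $y:\C^n\to[0,1]$, equal to $1$ outside $B_2$, such that
$$y\,df\wedge\dc f\leq\Lambda(\beta+\ddc y)\qquad\text{and}\qquad\int_{\{y<1\}}(\beta+\ddc y)^n\lesssim\frac{\cE(f)}\Lambda.$$
For a given $f$, we can take $y\equiv1$ when $\Lambda$ is large enough.
\end{lemma}

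\proof
Put $\theta:=\Lambda^{-1}df\wedge\dc f$. Let $\cF$ be the family of continuous functions $v:\C^n\to[0,1]$ with
\begin{equation}\label{e:sub}
\beta+\ddc v\geq v\theta
\end{equation}
in the sense of currents, and let $y:=\sup\cF$. For $|a|\geq2$, the function $(1-|z-a|^2)_+$ belongs to $\cF$, because it is $\beta$-psh and vanishes on the support of $\theta$. So $y=1$ outside $B_2$. If $\theta\leq\beta$, then $y\equiv1$.

The maximum of two continuous solutions of \eqref{e:sub} is again a solution. Indeed, near a point where they agree, the two right sides differ from the same constant form by at most $\eps\beta$, with $\eps$ arbitrarily small, and we can use the corresponding property of psh functions. Note also that if $v:\C^n\to[0,1]$ is continuous and $\beta+\ddc v\geq v\theta-\eps\beta$, then $v/(1+\eps)\in\cF$.

We obtain the regularity of $y$ by the usual translation argument. In this paragraph, a subscript $a$ denotes translation by $a\in\C^n$, and $C$ may depend on $\theta$. If $v\in\cF$, then $v_a/(1+C|a|)\in\cF$ by the last remark. Hence $y_a\leq(1+C|a|)y$ and $y$ is Lipschitz. As $\cF$ is stable under maxima, $y$ is a locally uniform limit of elements of $\cF$, so $y\in\cF$. Next, the form
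$$y_a\theta_a+y_{-a}\theta_{-a}-(y_a+y_{-a})\theta=(y_a-y_{-a})(\theta_a-\theta)+y_{-a}(\theta_a+\theta_{-a}-2\theta)$$
is bounded below by $-C|a|^2\beta$. The same remark gives $(y_a+y_{-a})/2\leq(1+C|a|^2)y$. So the real Hessian of $y$ is bounded above. Its trace is bounded below by \eqref{e:sub}, and therefore $y$ is $C^{1,1}$.

Put $P:=\beta+\ddc y$ and $Q:=P-y\theta$, so that $0\leq Q\leq P$ a.e. We claim that $Q^n=0$ a.e.\ on $\{y<1\}$. Otherwise, $Q$ is positive definite at a point $x$ with $y(x)<1$ where $y$ has a second order Taylor polynomial $q$. Choose first $\eps$ and then $r$ small. The function $q+\eps(r^2/2-|z-x|^2)$ is smaller than $1$ and satisfies \eqref{e:sub} on the ball $B(x,r)$. It is smaller than $y$ near the boundary of this ball and larger than $y$ at $x$. Taking its maximum with $y$ on the ball, we contradict the definition of $y$.

It follows that, a.e.\ on $\{y<1\}$,
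$$P^n=P^n-Q^n\leq n(P-Q)\wedge P^{n-1}\leq n\,\theta\wedge P^{n-1}.$$
(Inequalities of this type are familiar from bigness criteria for differences of nef classes, see e.g.\ \cite{Po}.) Finally, $P$ has the psh potential $|z|^2+y$, with values in $[0,17]$ on $B_4$. After regularizing it, we get $\int\theta\wedge P^{n-1}\lesssim\cN(\theta)=\cE(f)/\Lambda$.
\endproof

\begin{proposition}\label{p:trace}
Let $\mu$ satisfy {\rm(W)} and let $E$ be $(\delta,M)$-narrow with $0<\delta\leq1$. If $f$ is smooth with support in $E$, $0\leq f\leq1$ and $\cE(f)\leq M$, then
$$\mu(f)\lesssim A\,m_\alpha(\delta)^n\big(\delta^{-2}|E|\big)^{\alpha/2}(1+M)^{1/2}.$$
\end{proposition}

\proof
We can assume $M\geq1$. Put $L:=1+|\log\delta|$. For $i\geq0$, let $y_i$ be given by Lemma \ref{l:env} with $\Lambda_i:=4^iLM$, and set
$$f_i:=f\min\{1,2y_i\},\qquad f_{-1}:=0.$$
Then $0\leq f_i\leq f$, and $f_i=f$ for large $i$. Since $2dy_i\wedge\dc y_i\leq\ddc(y_i^2+2|z|^2)$, we have
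$$df_i\wedge\dc f_i\leq8y_i^2\,df\wedge\dc f+8\,dy_i\wedge\dc y_i\leq\ddc\Phi_i,$$
where $\Phi_i:=8\Lambda_i(|z|^2+y_i)+4(y_i^2+2|z|^2)$ is psh and $0\leq\Phi_i\lesssim\Lambda_i$ on $B_4$. So (W) applies to $f_i-f_{i-1}$ with $\Lambda\simeq\Lambda_i$.

We now estimate the $L^1$ norms. The function $h_i:=\min\{1,(3-4y_i)_+\}$ is supported in $B_2$ and equals $1$ where $f_i\neq f$. Apply Lemma \ref{l:BX} on $B_3$ to $\varphi=|z|^2+y_i$ and $\psi=|z|^2+1$. With Lemma \ref{l:env}, this gives $\cE(h_i)\lesssim4^{-i}L^{-1}$. Use Lemma \ref{l:narrow} with $\lambda:=\pi2^{-i-1}L^{-1}$ and $N:=2/\alpha$. Since $e^{-\pi/\lambda}\leq\delta^2\exp(-2^{i+1})$, we get $\|f-f_i\|_{L^1}\lesssim2^{-iN}\delta^2M$. This also holds for $i=-1$ because $|E|\lesssim\delta^2M$. On the other hand, $\|f_i-f_{i-1}\|_{L^1}\leq|E|$. Taking the geometric mean of the two bounds, we obtain
$$\mu(f)=\sum_{i\geq0}\mu(f_i-f_{i-1})\lesssim A\sum_{i\geq0}\big(2^{-iN}\delta^2M|E|\big)^{\alpha/2}\big(4^iLM\big)^{(1-\alpha)/2}.$$
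This is a geometric series of ratio $2^{-\alpha}$. The result follows since $m_\alpha(\delta)^n=\delta^{2\alpha}L^{(1-\alpha)/2}$.
\endproof

\proof[Proof of Proposition \ref{p:key}]
For $s\geq0$, put $U_s:=\{w>s\}$ and $M(s):=\int_{U_s}(\ddc\varphi)^n<\infty$. Let $\eps:=A\,m(\delta)^n$.

\smallskip\noindent{\bf Case 1: $\alpha=1$.} Each of (W) and (V) implies that $\mu$ has a density bounded by $A$. Put $\psi':=\psi+|z|^2-1$. The open set $U':=\{\psi'>\varphi\}$ satisfies $\emptyset\neq U_1\subset U'\subset U_0$. By the comparison principle,
$$\delta^{-2}|U'|\lesssim\int_{U'}\theta\wedge\beta^{n-1}\leq\int_{U'}(\ddc\psi')^n\leq\int_{U'}(\ddc\varphi)^n\leq A|U'|.$$
Thus $\eps=A\delta^2\gtrsim1$.

\smallskip\noindent{\bf Case 2: $\alpha<1$.} Let $0\leq s<s'\leq1$ and $\eta:=(s'-s)/4$. For $k=1,3$, put
$$f_k:=\min\{1,\eta^{-1}(w-s-k\eta)_+\},$$
extended by $0$ outside $G$. Let $M:=C\eta^{-n}M(s)$ with $C$ large. Lemma \ref{l:BX} for $\varphi$ and $\psi-s$ shows that $\cN(\1_{U_{s+\eta}}\theta)\leq M$ and $\cE(f_k)\leq M$. So $U_{s+\eta}$ and its Borel subsets are $(\delta,M)$-narrow. As $U_{s+\eta}$ is open and non-empty, Lemma \ref{l:narrow} implies
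\begin{equation}\label{e:positive}
M(s)>0\qquad\text{for }0\leq s<1.
\end{equation}

Apply Lemma \ref{l:narrow} to $E=U_{s+\eta}=\{f_1>0\}$, $h=f_1$ and $\lambda=M^{1/2}$, with $2N$ in place of $N$. Since $\exp(-\pi M^{-1/2})\lesssim M^N$, its two assertions give
\begin{equation}\label{e:volume}
|U_{s+2\eta}|\lesssim\delta^2\min\{M,M^{N+1}\}.
\end{equation}
We fix $N:=4/\alpha$. Under (V), we have
$$M(s')\leq\eps\big(\delta^{-2}|U_{s+2\eta}|\big)^\alpha.$$
Under (W), consider $f_3*\chi_r$, which is supported in $U_{s+2\eta}$ for small $r$. By \eqref{e:jensen} and Lemma \ref{l:BX}, used with translates of the functions $\phi$ in the definition of $\cN$, we have $\cE(f_3*\chi_r)\leq M$. Apply Proposition \ref{p:trace} and let $r\to0$. As $f_3=1$ on $U_{s'}$, we find
$$M(s')\leq\mu(f_3)\lesssim\eps\big(\delta^{-2}|U_{s+2\eta}|\big)^{\alpha/2}(1+M)^{1/2}.$$
In both cases, \eqref{e:volume} yields, with $\kappa:=(1+\alpha)/2<1$,
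\begin{equation}\label{e:iteration}
M(s')\lesssim\eps\,(s'-s)^{-2n}\min\{M(s)^\kappa,M(s)^2\}.
\end{equation}

We iterate this inequality twice. The numbers $a_k:=M(2^{-k})$ are bounded by $M(0)$ and satisfy $a_k\lesssim\eps4^{nk}a_{k+1}^\kappa$. Since $\kappa<1$, we get $M(1/2)=a_1\lesssim\eps^{1/(1-\kappa)}$, with a constant independent of $M(0)$. Next, the numbers $b_k:=M(3/4-2^{-k-2})$ satisfy $b_0=a_1$ and $b_{k+1}\leq C\eps4^{nk}b_k^2$. If $\eps$ is smaller than a constant depending only on $n$ and $\alpha$, then $C\eps b_0\leq4^{-n}$, and $b_k\leq4^{-nk}b_0$ by induction. Hence $M(3/4)=0$, which contradicts \eqref{e:positive}.
\endproof

\section{End of the proof of the continuity estimates}\label{s:proof}

We use spherical means whose radius depends on the point. As in Demailly's regularization \cite{De}, the loss of positivity is governed by the derivative of the mean with respect to the logarithm of the radius.

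\proof[Proof of Theorems \ref{t:main}(a) and \ref{t:Lp}]
Let $m:=m_\alpha$ for the first theorem and $m(r):=r^{2\alpha/n}$ for the second. Fix finitely many charts $z^i$ such that the sets $\{|z^i|<1/4\}$ cover $X$. In each of them, $\mu$ satisfies (W), resp.\ (V), with constant $CA$. Let $\rho_i$ be a smooth potential of $\omega$ near $\overline B_4$ and put $u_i:=u+\rho_i$. We normalize $u$ by $\min_Xu=0$.

By (F1), $u$ has some H\"older exponent $0<\gamma\leq\alpha/n$. Constants below may depend on $X,\omega,\alpha,A$ and $\gamma$, but not on the H\"older norm of $u$. For $\eps>0$, put $\widetilde m(r):=m(r)+\eps r^\gamma$. Uniformly in $\eps$, we have
\begin{equation}\label{e:doubling}
\eta^2\,\widetilde m(r)\lesssim\widetilde m(\eta r)\lesssim\eta^\gamma\,\widetilde m(r)\qquad\text{for }r>0,\ 0<\eta\leq1.
\end{equation}

For $|z^i(x)|\leq2$ and $r\leq1$, let $S_i(x,r)$ be the mean of $u_i$ on the sphere of centre $x$ and radius $r$ in the chart $z^i$. The Poisson-Jensen formula reads
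$$D_i(x,r):=S_i(x,r)-u_i(x)=\int_0^r\nu_i(x,s)\frac{ds}s,\qquad\nu_i(x,s):=\frac{c_n}{s^{2n-2}}\int_{B(x,s)}\ddc u_i\wedge\beta^{n-1}.$$
By Lelong's theorem, $\nu_i$ is non-decreasing in $s$. The current $\ddc u_i$ does not depend on $i$. Hence there are constants $C_0\geq1$ and $0<r_0\leq1/C_0$ such that
\begin{equation}\label{e:charts}
D_i(x,r)\leq C_0D_j(x,C_0r)\qquad\text{if }|z^i(x)|\leq2,\ |z^j(x)|\leq2,\ r\leq r_0.
\end{equation}

\smallskip\noindent{\bf Step 1: choice of a chart and a scale.}
Put $\tau_i:=-bu-a|z^i|^2\leq0$. The constant $a>0$ is fixed below, and $b>0$ is then chosen so that the smooth functions $\tau_i+bu_i=b\rho_i-a|z^i|^2$ are psh. Define
$$K:=\sup\Big\{\frac{D_i(x,re^{\tau_i(x)})}{\widetilde m(r)}:\ i\text{ arbitrary},\ |z^i(x)|<1,\ 0<r\leq r_0\Big\}.$$
This number is finite because $\eps>0$. We will bound it independently of $\eps$, and we can assume $K>0$.

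Given $x$, choose $j$ with $|z^j(x)|<1/4$. If $1/2\leq|z^i(x)|<1$, then $\tau_i(x)\leq\tau_j(x)-a/8$. For $a$ large, \eqref{e:charts} gives $D_i(x,re^{\tau_i(x)})\leq C_0K\widetilde m(C_0e^{-a/8}r)$. By \eqref{e:doubling}, we can therefore fix $a$, independently of $b$, so that
\begin{equation}\label{e:edge}
D_i(x,re^{\tau_i(x)})\leq K\widetilde m(r)/8\qquad\text{if }1/2\leq|z^i(x)|<1,\ r\leq r_0.
\end{equation}
The functions $\tau_j$ are uniformly bounded by (F1). So \eqref{e:charts} and \eqref{e:doubling} also give a constant $r_1>0$ such that
\begin{equation}\label{e:everywhere}
D_i(x,r)\lesssim K\widetilde m(r)\qquad\text{if }|z^i(x)|\leq2,\ r\leq r_1.
\end{equation}

Now fix $i$, $x_0$ and $r$ such that
$$D_i(x_0,re^{\tau_i(x_0)})>t/2,\qquad\text{where }t:=K\widetilde m(r).$$
We have $t\lesssim1$ by (F1). We can assume that $r$ is smaller than any given positive constant, as otherwise $K\lesssim1$. From now on, we work in the chart $z^i$ and drop the index from $S,D,\nu,\tau$. Since $\nu(x,r)\leq D(x,er)$, there is a constant $C_1$ with
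\begin{equation}\label{e:C1}
D(x,r)\leq C_1t\quad\text{and}\quad\nu(x,r)\leq C_1t\qquad\text{on }B_2.
\end{equation}
For $0<\eta<1$, \eqref{e:everywhere} and \eqref{e:doubling} give
$$D(x,r)\leq D(x,\eta r)+\nu(x,r)|\log\eta|\leq C\eta^\gamma t+\nu(x,r)|\log\eta|.$$
Choosing $\eta$ with $C\eta^\gamma\leq1/16$, we find that on $B_2$
\begin{equation}\label{e:mass}
D(x,r)\geq t/8\quad\Longrightarrow\quad\nu(x,r)\gtrsim t.
\end{equation}

\smallskip\noindent{\bf Step 2: loss of positivity.}
Put $v(x):=S(x,re^{\tau(x)})$. We claim that the continuous function $v+C_1bt\,u_i$ is psh on $B_1$.

Suppose first that $u_i$ is smooth. The function $H(x,s):=S(x,re^s)$ is such that $H(x,\operatorname{Re}\zeta)$ is psh in $(x,\zeta)$. Indeed, it is the mean of $u_i(x+re^\zeta\xi)$ over the unit vectors $\xi$. Near a given point, $\tau$ agrees to second order with the sum of its Levi form and the real part of a holomorphic polynomial. It follows that
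$$\ddc v\geq\frac{\partial H}{\partial s}(x,\tau(x))\,\ddc\tau.$$
By \eqref{e:C1}, $0\leq\partial H/\partial s\leq C_1t$ for $s\leq0$. Since $\ddc\tau\geq-b\,\ddc u_i$, the claim follows. In general, replace $u_i$ by $u_i':=u_i*\chi_\sigma$ and $\tau$ by the smooth function $\tau+b(u_i-u_i')\leq0$. The bounds on $\partial H/\partial s$ persist on $B_1$ under convolution, and we let $\sigma\to0$.

\smallskip\noindent{\bf Step 3: the bound for $K$.}
Let $\widehat u(x)$ be the mean of $u_i$ on the ball $B(x,r)$. This function is continuous and psh, and $0\leq\widehat u-u_i\leq C_1t$. The form $\ddc\widehat u$ has bounded coefficients and trace $\simeq r^{-2}\nu(x,r)$. Put $c_1:=1/(8C_1)$ and define on $G:=B_1$ the psh functions
$$\psi:=\frac4t\big(v+C_1bt\,u_i+c_1\widehat u\big)-1,\qquad\varphi:=\frac4t\big(1+C_1bt+c_1\big)u_i.$$
Their difference $w=\psi-\varphi$ satisfies
$$\frac4tD(x,re^{\tau(x)})-1\leq w(x)\leq\frac4tD(x,re^{\tau(x)})-\frac12.$$
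So $w(x_0)>1$. If $w(x)>0$, then $D(x,r)\geq D(x,re^{\tau(x)})>t/8$. In that case $x\in B_{1/2}$ by \eqref{e:edge} and $\nu(x,r)\gtrsim t$ by \eqref{e:mass}. Thus, conditions (i) and (iii) of Proposition \ref{p:key} hold with $\theta:=4c_1t^{-1}\ddc\widehat u$ and some $\delta\simeq r$. Since $t\lesssim1$, we have $(\ddc\varphi)^n\leq Ct^{-n}\mu$. The proposition, applied to the last measure, gives $t\lesssim m(\delta)\lesssim\widetilde m(r)$. This means $K\lesssim1$. Letting $\eps\to0$ in \eqref{e:everywhere}, we obtain, in every chart,
\begin{equation}\label{e:final}
D_i(x,r)\lesssim m(r)\qquad\text{for }x\in B_2,\ r\leq r_1.
\end{equation}

\smallskip\noindent{\bf Step 4: from means to differences.}
Put $g_r:=u_i*\chi_r*\chi_r$. By \eqref{e:final}, $|g_r-u_i|\lesssim m(r)$ on $B_1$. Moreover, the derivatives of order $k$ of
$$g_r-g_{2r}=(u_i*\chi_r-u_i*\chi_{2r})*(\chi_r+\chi_{2r})$$
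are $O(r^{-k}m(r))$. We sum over the scales $r,2r,4r,\ldots$ up to a fixed one. This gives $|\nabla^kg_r|\lesssim r^{-k}m(r)$ on $B_1$ whenever $k>2\alpha/n$. If $(n,\alpha)\neq(2,1)$, we take $k=1$ and $r=|\xi|$ and get $|u(z+\xi)-u(z)|\lesssim m(|\xi|)$. If $(n,\alpha)=(2,1)$, we take $k=2$ and get the bound for second differences.

In particular, $u$ has the H\"older exponent $\alpha/n$. Running the proof again with $\gamma=\alpha/n$ removes the dependence of the constants on $\gamma$. The last assertion of Theorem \ref{t:Lp} follows from H\"older's inequality, with $\alpha=1/p^*$.
\endproof

\proof[Proof of Theorem \ref{t:local}]
After a dilation, $\Omega\Subset B_1$. For $F$ and $\Phi$ as in (W), the mass of $\ddc\Phi$ on $B_2$ is $O(\Lambda)$. By \eqref{e:jensen}, the norm of $F*\chi_r$ in $W^*(\Omega)$ is $O(\Lambda^{1/2})$. So $\mu$ satisfies (W).

Let $\rho$ be a smooth psh defining function of $\Omega$ near $\overline\Omega$, scaled so that $\rho\leq u$ on the support of $\mu$. By the comparison principle, $\rho\leq u\leq0$ on $\Omega$. Setting $u:=\rho$ outside $\Omega$, we obtain a H\"older continuous psh function near $\overline\Omega$. It is bounded above by the Lipschitz function $\rho_+$, with equality outside $\Omega$. With the above notation, we deduce that $D(x,r)\lesssim r\leq m_\alpha(r)$ for $x\notin\Omega$.

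Let $K$ be the supremum of $D(x,r)/\widetilde m(r)$ for $x$ in a fixed small neighbourhood of $\overline\Omega$ and $r\leq r_0$, with $r_0$ small. If $K$ exceeds a large constant, then $D(x,r)\leq K\widetilde m(r)/16$ outside $\Omega$. This replaces \eqref{e:edge} and ensures that $\{w>0\}\Subset\Omega$. The analogue of \eqref{e:everywhere} holds by definition. The rest of the preceding proof applies with $\tau=0$, $b=0$ and $G=\Omega$.
\endproof

\section{From the potential to the measure}\label{s:converse}

We follow the interpolation idea of \cite{DKN}, but we regularize all the factors of the Monge-Amp\`ere product at once.

\proof[Proof of Theorem \ref{t:converse}]
For $0<\delta\leq1$, there is a smooth $\omega$-psh function $v_\delta$ such that
$$\|v_\delta-u\|_\infty\lesssim\delta^\gamma\qquad\text{and}\qquad\omega_\delta:=\omega+\ddc v_\delta\lesssim\delta^{\gamma-2}\omega.$$
This follows from Richberg's gluing. With the charts of Section \ref{s:proof}, take the regularized maximum, with parameter $\delta^\gamma$, of the functions $u_i*\chi_\delta-\rho_i-C\delta^\gamma|z^i|^2$ on $\{|z^i|<1\}$. For $C$ large, none of them contributes near the boundary of its domain. Their first and second derivatives are $O(\delta^{\gamma-1})$ and $O(\delta^{\gamma-2})$. So the result is smooth and $(1+C'\delta^\gamma)\omega$-psh, with second derivatives $O(\delta^{\gamma-2})$. It remains to divide by $1+C'\delta^\gamma$.

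Let $f$ be smooth with $\|f\|_*\leq1$. For $\delta'<\delta$, put $g:=v_{\delta'}-v_\delta$ and $S:=\sum_{j=0}^{n-1}\omega_{\delta'}^j\wedge\omega_\delta^{n-1-j}$, so that $\ddc g\wedge S=\omega_{\delta'}^n-\omega_\delta^n$. By Stokes' theorem and the Cauchy-Schwarz inequality,
$$\Big|\int_Xf(\omega_{\delta'}^n-\omega_\delta^n)\Big|^2\leq\Big(\int_Xdf\wedge\dc f\wedge S\Big)\Big(\int_Xdg\wedge\dc g\wedge S\Big)\leq n\cdot2\|g\|_\infty\lesssim\delta^\gamma.$$
Here we used that $S$ is cohomologous to $n\omega^{n-1}$. Letting $\delta'\to0$, we get
$$|\mu(f)|\lesssim\delta^{-n(2-\gamma)}\|f\|_{L^1}+\delta^{\gamma/2}.$$
The choice $\delta^{\gamma/2+n(2-\gamma)}=\|f\|_{L^1}$ gives $[\mu]_{\alpha(\gamma)}<\infty$.

For the second assertion, take a probability measure $\sigma$ on a compact set $Y\subset\{\zeta\in\C:|\zeta|<1/(2n)\}$ which gives mass $\simeq s^\gamma$ to the discs of radius $s\leq1$ centred on $Y$. We use a self-similar Cantor measure if $\gamma<1$ and the uniform measure on a circle if $\gamma=1$. Its logarithmic potential $P$ is $\gamma$-H\"older continuous. Apply Lemma \ref{l:ext} to $\sum P(z_j)$ plus a constant, and multiply by a small positive number. We get a $\gamma$-H\"older continuous $\omega$-psh function whose Monge-Amp\`ere measure satisfies $\mu\gtrsim\sigma^{\otimes n}$.

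For small $r$, let $0\leq h\leq1$ be a smooth function on $\C$, equal to $1$ on $Y$, supported in the $r$-neighbourhood of $Y$, and with $|\nabla h|\lesssim1/r$. This neighbourhood meets any disc of radius $s$ in a set of area $O(r^{2-\gamma}s^\gamma)$. So the logarithmic potential $Q$ of $dh\wedge\dc h$ is $O(r^{-\gamma})$ on bounded sets. The function $f:=\prod h(z_j)$ satisfies $df\wedge\dc f\leq n\,\ddc\sum Q(z_j)$. Using Lemma \ref{l:ext}, we obtain
$$\|f\|_*\lesssim r^{-\gamma/2},\qquad\|f\|_{L^1}\lesssim r^{n(2-\gamma)},\qquad\mu(f)\gtrsim1.$$
If $[\mu]_\alpha<\infty$, letting $r\to0$ gives $\alpha n(2-\gamma)\leq(1-\alpha)\gamma/2$, that is, $\alpha\leq\alpha(\gamma)$.
\endproof

\section{Optimality of the modulus of continuity}\label{s:example}

We prove here Theorem \ref{t:main}(b). As in the examples of \cite{Pl,GKZ}, the measure concentrates along hypersurfaces. We use tubes of radius about $\delta$ around graphs of degree about $|\log\delta|$. Suitable lines cross such a tube many times, while a function in the unit ball of $W^*(X)$ has bounded energy on each line. This is what produces the logarithm.

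Let $X$ be projective and let $\pi:X\to\P^n$ be a finite holomorphic map. Near a point where $\pi$ is unramified, we use affine coordinates $z=(z_1,z')=(z_1,z_2,z'')$ of $\P^n$ centred at the image of that point. On a small closed ball $\overline{B'}$ centred at $0$, choose a potential $\rho$ of $\omega$ with $\rho(0)=0$ and $\rho>0$ elsewhere. After dilating the coordinates, we have $\overline B_4\subset B'$ and $\max_{\overline B_4}\rho<\min_{bB'}\rho$.

If $f$ is smooth and $\|f\|_*\leq1$, then
\begin{equation}\label{e:line}
\int_{\Delta\cap B_3}df\wedge\dc f\lesssim1\qquad\text{for every complex affine line }\Delta.
\end{equation}
Indeed, let $T\geq df\wedge\dc f$ be closed with $\|T\|\leq1$. The current $\pi_*T$ has bounded degree and dominates $df\wedge\dc f$ in our chart. Average it over automorphisms of $\P^n$ close to the identity. We get a smooth closed positive form whose integral on any line is this degree. Letting the automorphisms tend to the identity gives \eqref{e:line}.

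For an integer $k\geq3$ and a small $\delta>0$, define
$$N:=\Big\lfloor\frac{|\log\delta|}{10}\Big\rfloor,\qquad h(z_2):=\Big(\frac{z_2+3}{10}\Big)^N,\qquad\zeta:=z_1-2^{-k}-h(z_2).$$
Note that $h\to0$ in $C^2(\overline B_4)$ as $\delta\to0$. Let $\lambda_r$ be $r^{-2}$ times the Lebesgue measure on the tube $\{|\zeta|\leq r,\ |z'|\leq1\}$. Implicit constants below are independent of $k$ and $\delta$.

\begin{lemma}\label{l:tube}
Let $0<\alpha<1$ and let $f$ be smooth with $\|f\|_*\leq1$. Then
\begin{align}
\lambda_r(|f|)&\lesssim r^{-2\alpha}\|f\|_{L^1}^\alpha&&\text{for }0<r\leq1,\label{e:tube1}\\
\lambda_r(|f|)&\lesssim N^{-(1-\alpha)/2}\,r^{-2\alpha}\|f\|_{L^1}^\alpha&&\text{for }0<r\leq\delta^{1/2}.\label{e:tube2}
\end{align}
\end{lemma}

\proof
For a function $F$ on the disc $\{|\zeta|<R\}$ and $r\leq R$, the inequalities of H\"older and Gagliardo-Nirenberg give
\begin{equation}\label{e:GN}
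r^{-2}\int_{|\zeta|<r}|F|\lesssim r^{-2\alpha}\|F\|_{L^{1/\alpha}}\lesssim r^{-2\alpha}\|F\|_{L^1}^\alpha\big(\|\nabla F\|_{L^2}+R^{-2}\|F\|_{L^1}\big)^{1-\alpha}.
\end{equation}
Apply this with $R=1$ for each fixed $z'$, integrate in $z'$ and use H\"older's inequality. Since $f$ is bounded in $W^{1,2}$, we obtain \eqref{e:tube1}.

For \eqref{e:tube2}, we slice the tube in the $z_2$ direction. Put $R:=\delta^{1/3}$. For $|s|<2$ we have $|h(s)|\geq10^{-N}\geq\delta^{1/4}$. So for $|\zeta|<R$, $|s|<2$ and $|z''|\leq1$ we can define
$$Z(\zeta,s):=(s+3)\Big(1-\frac\zeta{h(s)}\Big)^{1/N}-3,\qquad\Psi(\zeta,s,z''):=\big(2^{-k}+h(s),Z(\zeta,s),z''\big).$$
We have $h(Z)=h(s)-\zeta$. Hence, in the volume preserving coordinates $(\zeta,z_2,z'')$, the map $\Psi$ just replaces $s$ by $Z$. Both $Z-s$ and $\partial Z/\partial s-1$ are $O(\delta^{1/12})$. So $\Psi$ is injective, its Jacobian is comparable to $1$, and its image lies in $B_3$ and contains the support of $\lambda_r$.

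Let $J(s,z'')$ be the Dirichlet integral of $\zeta\mapsto f(\Psi(\zeta,s,z''))$ on $\{|\zeta|<R\}$, and put $J:=0$ for $|s|\geq2$. By conformal invariance, $J(s,z'')$ is the Dirichlet integral of $f$ on a domain in the line where $z_1=2^{-k}+h(s)$ and $z''$ is fixed. On this domain, the argument of $(z_2+3)/(s+3)$ is smaller than $1/N$ in absolute value. Rotating $s$ about $-3$ by the multiples of $2\pi/N$ therefore gives disjoint domains in the same line. By \eqref{e:line},
$$\sum_{j=0}^{N-1}J\big(e^{2\pi ij/N}(s+3)-3,z''\big)\lesssim1.$$
Integrating over $|s+3|<5$ and $|z''|\leq1$, we get $\int J\lesssim1/N$. We now integrate \eqref{e:GN} in $(s,z'')$ and use H\"older's inequality to obtain
$$\lambda_r(|f|)\lesssim r^{-2\alpha}\|f\|_{L^1}^\alpha\big(N^{-1/2}+R^{-2}\|f\|_{L^1}\big)^{1-\alpha}.$$
This proves \eqref{e:tube2} if $\|f\|_{L^1}\leq R^2N^{-1/2}$. Otherwise, $r^{-2}\|f\|_{L^1}\geq\delta^{-1/3}N^{-1/2}\gtrsim N^{1/\alpha}$, and \eqref{e:tube2} follows from \eqref{e:tube1} with $\alpha/2$ in place of $\alpha$.
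\endproof

\proof[Proof of Theorem \ref{t:main}(b)]
{\bf Step 1: the building block.}
Fix a smooth convex function $g$ with $g(s)=0$ for $s\leq-1$ and $g(s)=s$ for $s\geq1$. Put $a:=4n/\alpha$ and $t:=m_\alpha(\delta)$, and define $\eps$ by $\delta\eps^{-a}=t^{1/3}$. As $\delta\to0$, we have $\eps\to0$. We also have $t\eps^{-3}\to0$, because $\eps\geq\delta^{1/a}$. Set
$$q(z'):=\eps+\eps\,g\Big(2+\frac{1-|z'|^2}\eps\Big),\qquad\tau(z'):=\log\delta-a\log q(z').$$
For $|z'|^2\leq1+\eps$ we have $q=1+3\eps-|z'|^2$, so $\tau$ is psh there. For $|z'|\geq1$ we have $\eps\leq q\leq3\eps$, so $e^\tau\simeq t^{1/3}$ there. Everywhere, $e^\tau\leq t^{1/3}$ and $|\nabla^j\tau|\lesssim q^{-j}$ for $j=1,2$. Define
$$v:=t\big(\tau+g(\ell)\big),\qquad\text{where }\ell:=\log|\zeta|-\tau.$$
This function is smooth, it equals $t\log|\zeta|$ for $|\zeta|\geq e^{\tau+1}$, and
\begin{equation}\label{e:ddcv}
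\ddc v=t\,g''(\ell)\,d\ell\wedge\dc\ell+t\,(1-g'(\ell))\,\ddc\tau.
\end{equation}

Put $p_0:=(|z'|^2-1)_+^2$. Consider the disjoint sets $V_k:=\{|z_1-2^{-k}|<2^{-k-2}\}$ and put $W_k:=V_k\cap\{|z'|<1\}\subset B_2$. Given $k$ and $\eta>0$, the following hold on $B_4$ when $\delta$ is small enough.
\begin{itemize}
\item[(v1)] $v+2^{-k}p_0$ is psh. Indeed, where $|z'|^2\geq1+\eps$ we have $\ddc p_0\geq2\eps\,\ddc|z'|^2$ and $t\,\ddc\tau\geq-Ct\eps^{-2}\ddc|z'|^2$.
\item[(v2)] $v$ is pluriharmonic outside $V_k$, and $|v|\leq2^{-k}$.
\item[(v3)] The $C^2$ norm of $v$ outside $W_k$ is at most $\eta2^{-k}$. Indeed, it is $O(4^kt)$ outside $V_k$ and $O(t^{1/3}+t\eps^{-2})$ on $\{|z'|\geq1\}$.
\end{itemize}
For each $k\geq3$ we choose such a $\delta=\delta_k$, with $\delta_{k+1}<\delta_k^3$, and write $v_k,t_k$ for the corresponding $v,t$. One more smallness condition on $\delta_k$ appears in Step 3.

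\smallskip\noindent{\bf Step 2: the potential.}
Put $p:=p_0+(|z|^2-4)_+^2$. Choose $c_0$ strictly between $\max_{\overline B_4}\rho$ and $\min_{bB'}\rho$, and then $c_1>0$ small. Take a regularized maximum of $\rho$ and $c_0+c_1p$, subtract $\rho$, and extend by $0$ outside $B'$. This gives a $C^{1,1}$ $\omega$-psh function $u_0$ on $X$ with $u_0+\rho=c_0+c_1p$ on $B_4$. Let $\chi$ be a cut-off function supported in $B_4$ and equal to $1$ near $\overline B_3$. Define the continuous function
$$u:=u_0+c_1\chi\sum_{k\geq3}v_k.$$
We have $\ddc p\geq\beta$ outside $B_3$. By (v1) and (v3), with $\eta$ a small fixed constant, $u$ and its partial sums are $\omega$-psh. Let $\mu:=(\ddc u+\omega)^n$.

On $W_k$, the function $p$ vanishes and the $v_l$ with $l\neq k$ are pluriharmonic. Let $x_k\in W_k$ be the point where $z'=0$ and $\zeta=0$. Since $\tau(0)\leq\log\delta_k$, the mean of $u+\rho$ on the circle $\{z'=0,\ |\zeta|=e\delta_k\}$ exceeds its value at $x_k$ by at least $c_1t_k$. The contribution of $\rho$ is $O(\delta_k^2)=o(t_k)$. So for large $k$ there is a vector $\xi_k$ with $|\xi_k|=e\delta_k$ and
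$$u(x_k+\xi_k)+u(x_k-\xi_k)-2u(x_k)\geq c_1t_k\gtrsim m_\alpha(|\xi_k|).$$

\smallskip\noindent{\bf Step 3: the measure.}
It remains to show that $[\mu]_\alpha<\infty$. By (v3), the partial sums of $u$ have uniformly bounded second derivatives outside $\bigcup W_k$. Passing to the limit, we get
$$\mu\lesssim\omega^n+\sum_k\mu_k,\qquad\text{where }\mu_k:=\1_{W_k}(\ddc v_k)^n.$$
Since $\tau$ depends only on $z'$, \eqref{e:ddcv} shows that $\mu_k$ is supported in $\{e^{\tau-1}\leq|\zeta|\leq e^{\tau+1}\}$ and that its density is at most a constant times
\begin{equation}\label{e:density}
t^ne^{-2\tau}q^{2-2n}=t^n\delta^{-2}q^{2a+2-2n}\lesssim t^n\delta^{-2}.
\end{equation}
If $\alpha=1$, then $t^n=\delta^2$. As the $W_k$ are disjoint, $\mu$ has a bounded density and we are done.

Assume $\alpha<1$. Cutting $W_k$ into the sets $\{2^{-j}<q\leq2^{1-j}\}$, we find
$$\mu_k\lesssim t^n\sum_j4^{nj}\lambda_{r_j},\qquad r_j:=e\,2^{aj}\delta.$$
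The sum runs over the $j\geq0$ with $2^{1-j}\geq\eps$, so all the $r_j$ are smaller than $1$. Let $f$ be smooth with $\|f\|_*\leq1$ and put $I:=\|f\|_{L^1}$. If $r_j\leq\delta^{1/2}$, we use \eqref{e:tube2}. Otherwise, we use \eqref{e:tube1} and $2^{\alpha aj}\gtrsim\delta^{-\alpha/2}\gtrsim N^{1/2}$. In both cases,
$$\lambda_{r_j}(|f|)\lesssim2^{-\alpha aj}\delta^{-2\alpha}N^{-(1-\alpha)/2}I^\alpha\simeq2^{-4nj}\,t^{-n}I^\alpha.$$
Hence $\mu_k(|f|)\lesssim I^\alpha$, uniformly in $k$.

This bound improves when $I$ is far from $\delta^2$. If $I\geq\delta$, then \eqref{e:tube1} with exponent $\alpha/2$ gives
$$\mu_k(|f|)\lesssim t^n\delta^{-\alpha}I^{\alpha/2}\lesssim N^{1/2}\delta^{\alpha/2}I^\alpha.$$
If $I\leq\delta^3$, then \eqref{e:density} gives $\mu_k(|f|)\lesssim N^{1/2}\delta^{1-\alpha}I^\alpha$. So, if $\delta_k$ is chosen small enough, we have $\mu_k(|f|)\leq2^{-k}I^\alpha$ unless $\delta_k^3<I<\delta_k$. The latter holds for at most one $k$. Summing over $k$, we conclude that $|\mu(f)|\leq\mu(|f|)\lesssim I^\alpha$.
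\endproof

\begin{remark}\rm\label{r:general}
The projectivity of $X$ was used only for \eqref{e:tube2}. On an arbitrary compact K\"ahler manifold, the same construction with $t:=\delta^{2\alpha/n}$ needs only \eqref{e:tube1}. It gives Theorem \ref{t:main}(b) with $r^{2\alpha/n}$ in place of $m_\alpha(r)$. So the power $2\alpha/n$ cannot be increased on any $(X,\omega)$.
\end{remark}

\end{document}
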